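\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}
\def\A{\mathscr A}\def\E{\mathscr E}\def\F{\mathscr F}\def\G{\mathscr G}
\def\L{\mathscr L}\def\M{\mathscr M}\def\N{\mathscr N}\def\O{\mathscr O}
\def\H{\mathcal H}\def\one{\mathbf 1}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\RH{\mathrm{RH}}\def\GL{\mathrm{GL}}\def\Mer{\mathrm{Mer}}
\def\In{\operatorname{in}}

\title[Fuchsian difference modules in several variables]
{Stokes structure of Fuchsian difference modules in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

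\begin{document}
\begin{abstract}
We define Stokes structures for rational difference systems in $n$ variables and prove that they form a category equivalent to that of Fuchsian difference modules. This solves Birkhoff's generalized Riemann problem for such systems in any number of variables, with arbitrary turning points and resonances. The Mellin transforms of all regular holonomic $\mathcal D$-modules on a torus belong to this class.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fuchsian difference modules}
Let $s=(s_1,\dots,s_n)$. A \emph{difference module} is a finite-dimensional $\C(s)$-vector space $M$ with an action $(\psi_\gamma)$ of $\Z^n$ such that $\psi_\gamma(fv)=f(s+\gamma)\psi_\gamma(v)$. Its invariant sections are called \emph{flat}. In a basis they are the solutions of a compatible system
\[
Y(s+\one_j)=A_j(s)Y(s)\qquad(j=1,\dots,n),
\]
where $\one_j$ is the $j$-th unit vector.

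We call $M$ \emph{mild} if in some basis all entries of the $A_j^{\pm1}$ have degree at most zero. The limits $\lim_{t\to\infty}A_j(ts)$ are then commuting matrices over $\C(\P^{n-1})$. We call $M$ \emph{Fuchsian} if the basis can be chosen so that these limits are semisimple. Mellin transforms of regular holonomic $\mathcal D$-modules on $(\C^*)^n$ are Fuchsian (Proposition \ref{Mellin}). Hence so are the contiguity relations of Euler integrals $\int f_1^{s_1}\cdots f_n^{s_n}\omega$.

\subsection{Stokes structures in several variables}
In one variable, Shamoto \cite{Sh1} describes a mild module near infinity by a filtered sheaf on the circle of directions. It is a module over a sheaf of periodic functions, and the filtration records the growth of solutions.

In $n$ variables our periodic functions are the rational functions of $q_j=e^{2\pi is_j}$. A Stokes structure consists of a vector space $V$ over $\C(q)$, a lattice $\Lambda_\sigma\subset V$ over $\C[q^{\pm1}]$ for each chamber $\sigma$ of a rational hyperplane arrangement, and a growth function $\nu_s$ on $V$ for each general direction $s$. The matrices relating the lattices generalize Birkhoff's connection matrix. We require that $\nu_s$ split locally, with holomorphic exponents (Definition \ref{Def}).

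For $n\ge2$ there is a hypersurface $Z$ of special directions. Along it the exponents coalesce or ramify, and along its rational hyperplanes they contain terms such as $s_1\log(s_1/s_n)$.

\subsection{Main result}
\begin{theorem}[Theorem \ref{Main}]\label{Intro}
For every $n\ge1$ there is a functor $\RH$ from mild difference modules in $n$ variables to Stokes structures. Its restriction to Fuchsian modules is an equivalence of categories.
\end{theorem}

Thus every Stokes structure comes from a compatible system with \emph{rational} coefficients, unique up to a rational gauge transformation among Fuchsian systems. We also obtain an analog of the theorem of Kashiwara and Kawai \cite{KK} that holonomic systems become regular over operators of infinite order.

\begin{corollary}\label{Cor}
Every mild module is carried to a Fuchsian module by a gauge transformation $\Phi$ such that $\Phi^{\pm1}$, multiplied by a polynomial, are entire of exponential type zero. The Fuchsian module is unique up to isomorphism.
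\end{corollary}

For $n=1$ the inverse problem goes back to Birkhoff \cite{Bi}; see also \cite{PS,Bo,Kr}. The local correspondence is proved in \cite{Sh1} for mild modules and in \cite{Sh2} for wild ones. A global $q$-analog in one variable, formulated by Kontsevich and Soibelman, is proved in \cite{BP}. In several variables, Aomoto \cite{Ao} studied asymptotic solutions along lattice directions, Praagman \cite{Pr} formal decompositions, Loeser and Sabbah \cite{LS} determinants, and Sabbah \cite{Sa} the location of poles. We know of no earlier solution of the inverse problem for additive systems of arbitrary rank with $n\ge2$.

The main point is essential surjectivity. Solving Birkhoff's problem in $s_1$ gives coefficients that satisfy discrete isomonodromy equations in the other variables, and one has to show that these solutions are rational. We build a bundle on $\P^n$ minus the codimension two set defined by $Z$, and extend it across that set. Near $Z$ we approximate it, with exponentially small error, by an isomonodromic family of rational systems in one variable. That family extends because its inverse Mellin transform is regular holonomic. A related use of Deligne's extension theorem, for Schlesinger systems, appears in \cite{Co}.

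We do not treat wild modules. For mild modules that are not Fuchsian, $\RH$ forgets subexponential factors such as $e^{\sqrt s}$.

\subsection{Outline of the paper}
Notation is fixed in \S\ref{Prel}, and Stokes structures are defined in \S\ref{SSt}. In \S\ref{SRH} we deduce the main theorem from two asymptotic theorems and an extension theorem. These are proved in \S\ref{SAs} and \S\ref{SExt}.

\section{Preliminaries}\label{Prel}

\subsection{Sectors and periodic functions}
Let $H_\infty=\P^n\setminus\C^n$. A vector $d\ne0$ defines a point $[d]\in H_\infty$. A \emph{sector} about $d$, of aperture $\delta$, is a union of balls $\bigcup_{t>t_0}B(td,\delta t)$. We shrink sectors without mention. A function has \emph{exponential growth} if it is $O(e^{C|s|})$, and is \emph{small} if it is $O(e^{-c|s|})$ for some $c>0$.

Put $q^m=e^{2\pi i\,m\cdot s}$, $R=\C[q_1^{\pm1},\dots,q_n^{\pm1}]$ and $F=\C(q)$. For $f=\sum f_mq^m\in R$ set
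\[
\nu_s(f)=\max\{\Re(2\pi i\,m\cdot s)\mid f_m\neq0\},
\]
and extend $\nu_s$ to $F$ by $\nu_s(f/g)=\nu_s(f)-\nu_s(g)$. We say that $f$ is \emph{dominated} at $s$ if a single $m$ attains the maximum. Let $\A_d\subset F$ be the ring of fractions whose denominator is dominated at $d$. Each $f\in\A_d$ is holomorphic and $O(e^{\nu_s(f)})$ on a sector about $d$.

\begin{lemma}\label{Fourier}
Let $f$ be holomorphic, $\Z^n$-periodic and of exponential growth on a sector about $d$. For every $N$, a finite partial sum of its Fourier series approximates it up to $O(e^{-N|s|})$ on any given thinner sector. If $1/f$ has the same properties, the series has a single largest term at $d$.
\end{lemma}
\begin{proof}
Cauchy's estimate gives $\Re(2\pi i\,m\cdot d)\le C-\delta|m|$ on the support of the series, and the first assertion follows. The sums of the largest terms of $f$ and of $1/f$ are Laurent polynomials with product $1$.
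\end{proof}
The lemma also holds with a holomorphic parameter.

\subsection{Extension of sheaves}
The first tool is a form of the Malgrange--Sibuya theorem.

\begin{lemma}\label{Glue}
Let $\E$ be a vector bundle on a polydisc minus a coordinate hyperplane $\hbar=0$. Suppose that it has holomorphic frames $f_I$ on a finite open cover, with transition matrices $1+O(e^{-c/|\hbar|})$. Suppose that the cover has a partition of unity whose derivatives, and the inverse distances of whose supports to the boundaries, grow polynomially in $1/|\hbar|$.

Then near the origin $\E$ has a holomorphic frame $f_IG\,(1+O(e^{-c/|\hbar|}))$, where $G$ is smooth and invertible across $\hbar=0$, with holomorphic Taylor series along $\hbar=0$.
\end{lemma}
\begin{proof}
The partition of unity gives a smooth frame whose $\bar\partial$-connection form vanishes to infinite order along $\hbar=0$. Extend this form by zero and apply the integrability theorem of \cite{KM}.
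\end{proof}
Our covers will consist of sectors and of half-planes overlapping in strips. They have such partitions of unity.

\begin{theorem}[\cite{FG,Si}]\label{Codim3}
A reflexive coherent sheaf on the complement of an analytic subset of codimension at least three in a complex manifold extends uniquely to a reflexive coherent sheaf.
\end{theorem}

\section{Stokes structures}\label{SSt}

\subsection{Lattices}
Let $\H$ be a finite set of primitive vectors of $\Z^n$, taken up to sign. The hyperplanes $m^\perp$, $m\in\H$, divide $\R^n$ into chambers. A \emph{lattice system} is an $F$-vector space $V$ of finite dimension $r$ together with a free $R$-submodule $\Lambda_\sigma$ of rank $r$ for each chamber $\sigma$. We require that
\[
\C(q^m)\,\Lambda_\sigma=\C(q^m)\,\Lambda_{\sigma'}
\]
when $\sigma$ and $\sigma'$ are adjacent along $m^\perp$.

If $m\cdot d\neq0$ for all $m\in\H$, put $\L_d=\A_d\Lambda_\sigma$, where $\Re d\in\overline\sigma$. This does not depend on $\sigma$. Indeed, if $\Re d$ lies on $m^\perp$, then $\Im(m\cdot d)\ne0$, so every nonzero polynomial in $q^m$ is a unit of $\A_d$.

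\subsection{Indexes}\label{Index}
An \emph{index} is a holomorphic germ $S(s)$, homogeneous of degree one, such that each $\exp(\partial S/\partial s_j)$ is an algebraic function.

Near a general point of a conic hypersurface $y=0$, a branch of $S$ satisfies
\[
\partial S/\partial s_j=b_j\log y+(\text{a function holomorphic in }y^{1/N}),\qquad b\in\mathbb Q^n .
\]
The symmetry of the Hessian forces $b$ to be conormal to the hypersurface. So $b=0$ unless the hypersurface is a rational hyperplane. In all cases Euler's formula shows that $S$ has a holomorphic limit on the hypersurface. We call it the \emph{restriction} of $S$.

\subsection{The category of Stokes structures}
A \emph{general} point of a cone is one outside a nowhere dense algebraic subcone.

\begin{definition}\label{Def}
A \emph{Stokes structure} consists of a lattice system, a conic algebraic hypersurface $Z\subset\C^n$, and functions $\nu_s\colon V\to\R\cup\{-\infty\}$ for $s\notin Z$. The rational hyperplanes contained in $Z$ are to be those given by $\H$, and two conditions are imposed.
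\begin{enumerate}
\item[(S1)] For each $d\notin Z$ there are a basis $e_1,\dots,e_r$ of $\L_d$ and indexes $S_1,\dots,S_r$ such that, on a conic neighborhood of $d$,
\[
\nu_s\Big(\sum f_ie_i\Big)=\max_i\big(\nu_s(f_i)+\Re S_i(s)\big)\qquad(f_i\in F).
\]
We call $(e_i)$ a \emph{splitting basis}. The dual basis and the indexes $-S_i$ define the dual function $\nu_s^*$ on $V^*$.
\item[(S2)] Let $d\ne0$ be a general point of $Z$, and let $\Re d\in\overline\sigma$. If $m\cdot d=0$ with $m\in\H$, let $k=\C(q^m)$ and let $\Omega$ be the closed half-space bounded by $\Re(m\cdot s)=0$ on the side of $\sigma$. Otherwise let $k=\C$ and $\Omega=\C^n$. Then there are a basis $(e_i)$ of $\A_d\Lambda_\sigma$ and holomorphic germs $c_i$ on $(Z,d)$, homogeneous of degree one, with the following properties.
\begin{enumerate}
\item[(a)] When $s\in\Omega\setminus Z$ tends to a point $s_0\in Z$ near $d$, we have $\nu_s(e_i)\to\Re c_i(s_0)$ and $\nu^*_s(e_i^*)\to-\Re c_i(s_0)$.
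\item[(b)] At each $s\in\Omega\setminus Z$ near $d$ there is a splitting basis each of whose members lies in some $W_c=\sum_{c_i=c}ke_i$ and has an index restricting to $c$.
\end{enumerate}
\end{enumerate}
A \emph{morphism} is an $F$-linear map that preserves the lattices, on a common refinement of the arrangements, and does not increase $\nu_s$ for general $s$.
\end{definition}

Condition (S2) is the form that local splitting takes on $Z$. It says that the structure decomposes according to the restrictions of the indexes, and that each summand involves only those periodic functions that are constant on $Z$. Within a summand the indexes may ramify and have Stokes phenomena among themselves. For $n=1$ the condition is empty.

\section{Riemann--Hilbert correspondence for Fuchsian modules}\label{SRH}

\subsection{Lattices in a mild module}
We use the following form of Sabbah's theorem on poles \cite{Sa}. Write $\Mer$ for meromorphic functions.

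\begin{lemma}\label{Lat}
Let $M$ be mild. There is a finite set $\H$ such that, for general $a\in\R^n$, there are a reflexive sheaf $\E$ on $\P^n$ with generic fiber $M$ and $\Z^n$-stable holomorphic vector bundles $\E_\sigma\subset\Mer\otimes M$ on $\C^n$ with these properties.
\begin{enumerate}
\item $\psi_\gamma$ is an isomorphism on $\E$ outside finitely many hyperplanes $m\cdot s=\alpha$ with $m\in\H$ and $m\cdot\gamma\ne0$.
\item $\E=\E_\sigma$ near the tube $\Re s\in a+\overline\sigma$.
\item For chambers adjacent along $m^\perp$, the bundles $\E_\sigma$ and $\E_{\sigma'}$ differ only along finitely many families $m\cdot s\in\alpha+\Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
A basis as in the definition of mildness gives a lattice along every prime divisor. We keep the one along $H_\infty$.

The stabilizer of a prime divisor in $\C^n$ is saturated, so its orbit is a copy of $\Z^l$ with $l\ge1$. We have $l=1$ exactly for the hyperplanes $m\cdot s=\alpha$. Join the members of an orbit by the translations $\one_j$. The $\psi_{\one_j}$ match the lattices along all but finitely many edges in total. After these edges are deleted, an orbit has one infinite component if $l\geq2$, and at most two if $l=1$.

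Far out in an end, the lattices are stable under the stabilizer. They therefore extend to an equivariant family of lattices on the whole orbit. For $l\ge2$ use this family. For $l=1$, define $\E_\sigma$ by the end with the sign of $m\cdot\sigma$, and define $\E$ along $m\cdot s=\alpha$ by the end with the sign of $\Re\alpha-m\cdot a$. In $\E$ only finitely many lattices have been changed.

The locus where $\E_\sigma$ is not locally free is periodic, and its intersection with the tube lies in a proper algebraic subset. So it is empty.
\end{proof}

Choose a conic hypersurface $Z$ containing the hyperplanes of $\H$, such that on $H_\infty\setminus[Z]$ the sheaf $\E$ is locally free and the joint eigenvalues of the $\psi_\gamma$ have constant multiplicities. Add to $\H$ all rational hyperplanes contained in $Z$. We measure growth in local frames of $\E$ at infinity, and write a frame as the matrix of its columns.

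\subsection{Riemann--Hilbert functor}
The next theorem is proved in \S\ref{SAs}.

\begin{theorem}\label{Exist}
For each $d\notin Z$ there are a flat frame $Y$ of $\E$ on a sector about $d$ and a diagonal matrix $S$ of indexes such that $|(Ye^{-S})^{\pm1}|\le e^{o(|s|)}$.
\end{theorem}

Apply it to a general $\gamma\in\sigma\cap\Z^n$. By $\psi_\gamma$ the frame extends to a flat frame $Y_\sigma$ of $\E_\sigma$ on $\C^n$. In any basis of $M$ we have
\begin{equation}\label{mean}
\int_{B(s,1)}\log^+|Y_\sigma^{\pm1}|\le C(1+|s|).
\end{equation}
It suffices to check this in a mild basis. The point $s$ is moved into the sector by $O(|s|)$ steps $\gamma$. The matrix of the $j$-th step and its inverse are bounded by $C\prod_l(1+|s|)/|j-\xi_l(s)|$, where the $\xi_l(s)$ are the roots of their denominator on the line $s+\C\gamma$. By Stirling's formula the logarithm of the product is at most
\[
C(1+|s|)+\sum_l\log^+\big(1/\mathrm{dist}(\xi_l(s),\Z)\big).
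\]
The last sum has bounded means, because $\xi_l(s+x\gamma)=\xi_l(s)-x$.

For holomorphic functions, \eqref{mean} implies exponential growth. For adjacent chambers, $Y_\sigma^{-1}Y_{\sigma'}$ becomes entire after multiplication by a polynomial in $q^m$. It is periodic, so it then has entries in $R$. Hence the $R$-spans $\Lambda_\sigma$ of the $Y_\sigma$ form a lattice system $V$. By the same argument, $\Lambda_\sigma$ consists of the flat sections that are holomorphic and of exponential growth on a sector about a general point of $\sigma$. So it is independent of the choices.

Let $d\notin Z$ and $\Re d\in\overline\sigma$. The frame of Theorem \ref{Exist} is $Y_\sigma g$, where $g^{\pm1}$ are periodic and of exponential growth. Truncate $g$ by Lemma \ref{Fourier}. We obtain a basis $e$ of $\A_d\Lambda_\sigma$ with
\begin{equation}\label{trunc}
e=Y\,(1+O(e^{-N|s|})),\qquad N\text{ as large as we wish.}
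\end{equation}
For $v\in\L_d$ put
\[
\nu_d(v)=\lim_{\delta\to0}\limsup_{t\to\infty}\ t^{-1}\log\sup_{B(td,\delta t)}|v| .
\]
By \eqref{trunc} this function extends to $V$ and satisfies (S1), with splitting basis $e$. In \S\ref{SAs} we also prove:

\begin{theorem}\label{ThS2}
These data satisfy {\rm(S2)}.
\end{theorem}

We call the resulting Stokes structure $\RH(M)$. A morphism of difference modules has polynomial growth on general sectors, so $\RH$ is a functor.

\subsection{Statement of the main theorem}
\begin{theorem}\label{Main}
The functor $\RH$ is an equivalence from the category of Fuchsian difference modules in $n$ variables to the category of Stokes structures.
\end{theorem}

\subsection{Full faithfulness}\label{FF}
Faithfulness is clear. Let $M,M'$ be mild, and use the same $\H$, $a$ and $Z$ for both. A morphism $\RH(M)\to\RH(M')$ defines a flat meromorphic section $\Phi$ of $\mathrm{Hom}(M,M')$. It maps $\E$ to $\E'$ on $\C^n$ by Lemma \ref{Lat}(2). By (S1) we have $|\Phi|\le e^{o(|s|)}$ in general directions. The maximum principle on transversal discs then shows that a polynomial multiple of $\Phi$ is entire of exponential type zero.

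Suppose that $M$ and $M'$ are Fuchsian. Restrict $\Phi$ to a line $s_0+x\gamma$, where $\gamma\in\Z^n$ is general. Near $x=\infty$ it satisfies $\Phi(x+1)=A(x)\Phi(x)$, with $A$ holomorphic at infinity and $A(\infty)$ semisimple.

Assume that $\Phi$ has an essential singularity there, and put $M_j(t)=\max_{|x|=t}|\Phi^{(j)}|$. The function $\log M_j$ is convex in $\log t$ and is $o(t)$. Hence $M_j(t+C)/M_j(t)\to1$ for every $C$, and Cauchy's estimate gives $M_{j+1}=o(M_j)$. The equation and its derivative now give
\[
\Phi'=(A(\infty)-1)\Phi+o(M_1)+O(M_0/t),\qquad
(A(\infty)-1)\Phi'=o(M_1)+O(M_0/t).
\]
The first formula bounds the component of $\Phi'$ in the kernel of $A(\infty)-1$, and the second bounds the component in its image. So $M_1=O(M_0/t)$, and $M_0$ grows polynomially. This is a contradiction.

Thus a polynomial multiple of $\Phi$ is entire and is polynomial separately in $n$ independent directions. Therefore $\Phi$ is rational.

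\subsection{Essential surjectivity}
Fix a Stokes structure, and let $Z_\infty=[Z]\subset H_\infty$.

\subsubsection{The bundle on $\C^n$}
The matrices relating adjacent lattices have denominators $p(q^m)$. Choose $a\in\R^n$ such that none of them vanishes on the corresponding wall $\Re(m\cdot s)=m\cdot a$. Define $\E\subset\Mer\otimes_FV$ by $\E_s=\O_s\Lambda_\sigma$ for $\Re s\in a+\overline\sigma$. This is a vector bundle on $\C^n$.

Let $\psi_\gamma$ act by translation on $\Mer$ and trivially on $V$. Then $\psi_\gamma\E$ and $\E$ differ only along zeros of the $p(q^m)$ at bounded distance from the walls. These form finitely many hyperplanes.

\subsubsection{General directions}
Let $z\in H_\infty\setminus Z_\infty$. Call a holomorphic frame of $\E$ near $z$ \emph{adapted} if its matrix with respect to each frame $ee^{-S}$ from (S1) is $O(|s|^\epsilon)$ for all $\epsilon>0$, with inverse $O(|s|^{1-\epsilon})$ for some $\epsilon>0$. Any two adapted frames define the same extension of $\E$ across $H_\infty$.

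\begin{lemma}\label{Generic}
Adapted frames exist. The resulting bundle on $\P^n\setminus Z_\infty$ is preserved by the $\psi_\gamma$ near $H_\infty\setminus Z_\infty$, and they act semisimply on its fibers there.
\end{lemma}
\begin{proof}
Cover the circle of directions over $z$ by sectors with splitting bases $e^I$. Multiply the basis vectors by monomials so that indexes that are congruent modulo $2\pi i\,\Z^n\cdot s$ become equal.

Write $e^I=e^Jg$ on an overlap. Every monomial $q^m$ in the expansion of $g_{ji}$ satisfies $\Re(2\pi i\,m\cdot s+S_j-S_i)\le0$ on an open set. By the open mapping theorem, either the inequality is strict, or $m=0$ and $S_i=S_j$. Hence $e^Sge^{-S}$ is a constant matrix commuting with $S$, plus a small one.

The constants form a cocycle on the circle. Let $\hbar$ be a local equation of $H_\infty$. We can choose constant matrices $C_I$ and $L$ commuting with $S$, where the eigenvalues of $L$ have real parts in $[0,1)$, such that the frames $e^Ie^{-S}C_I\hbar^L$ agree up to small errors. Lemma \ref{Glue} gives an adapted frame. In it $\psi_\gamma$ tends to a conjugate of $\exp(-\gamma\cdot\nabla S)$.
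\end{proof}

\subsubsection{End of the proof}
The following theorem is proved in \S\ref{SExt}.

\begin{theorem}\label{Ext}
The bundle $\E$ on $\P^n\setminus Z_\infty$ extends to a reflexive coherent sheaf on $\P^n$.
\end{theorem}

For a suitable polynomial $b$, the map $b\psi_\gamma$ sends $\E$ into $\E((\deg b)H_\infty)$ outside $Z_\infty$, and hence everywhere. By GAGA, both $\E$ and this map are algebraic. So the generic fiber $M$ of $\E$ is a difference module. It is Fuchsian by Lemma \ref{Generic}.

In general directions, the frames $ee^{-S}$ and their inverses have polynomial growth in a basis of $M$. Therefore $\RH(M)$ has the given lattices and the given $\nu_s$. This proves Theorem \ref{Main}.

For Corollary \ref{Cor}, take the Fuchsian module with the same Stokes structure and apply the first paragraph of \S\ref{FF}. Uniqueness holds because such a gauge transformation preserves the lattices and $\nu_s$. \qed

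\subsection{Examples}
The module of the Beta function $\mathrm B(s_1,s_2)$ has index
\[
s_1\log s_1+s_2\log s_2-(s_1+s_2)\log(s_1+s_2).
\]
Here $Z$ consists of three lines. The lattice of the positive quadrant is $R\,\mathrm B$, and crossing the wall $s_1=0$ multiplies it by $1-q_1$.

\begin{proposition}\label{Mellin}
Let $\M$ be a regular holonomic algebraic $\mathcal D$-module on $(\C^*)^n$. Put $s_j=-x_j\partial_{x_j}$ and $\psi_\gamma=x^\gamma$. Then $M=\C(s)\otimes_{\C[s]}\M$ is Fuchsian.
\end{proposition}
\begin{proof}
By \cite{KK}, applied on a compactification, $\M$ has a good filtration whose graded module has reduced annihilator. Localizing the Rees module gives a $\psi$-stable submodule $L$, spanning $M$, over the local ring of $H_\infty$. Its reduction is the generic fiber of $\operatorname{gr}\M$ under $T^*(\C^*)^n\to\C^n_s$, on which the $x_j$ act semisimply.

The dimension of this fiber is the Euler characteristic of $\M$ by \cite{FK}, and that is $\dim M$ by \cite{LS}. Hence $L$ is free of rank $\dim M$.
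\end{proof}

\section{Proof of Theorems \ref{Exist} and \ref{ThS2}}\label{SAs}

\subsection{Slow frames}
We work near a point $[d]$ where $\E$ is locally free, with $|d|=1$. If $d$ lies on no hyperplane of $\H$, put $x=s$. If it lies on exactly one, we may assume that this is $s_1=0$. We then put $x=(s_2,\dots,s_n)$, regard $s_1$ as a parameter, and use only the translations of $x$ until \S\ref{Hyp}.

In both cases we have a compatible system $Y(x+\one_j)=A_j(x)Y(x)$, $x\in\C^\ell$, whose matrices are holomorphic and invertible at $[d]$. All constructions below are holomorphic in the parameter.

Write the distinct joint eigenvalues at $[d]$ as $\exp w_\alpha$, with $w_\alpha\in\C^\ell$. Let $Dx$ be the diagonal matrix with entries $w_\alpha\cdot x$, repeated according to multiplicity. A \emph{block} matrix is one commuting with $D$. For a periodic matrix $g$, let $g^0$ be the block part of its constant Fourier coefficient. Let $\kappa_0$ be the least nonzero value of $|w_\alpha-w_\beta+2\pi im|$.

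For a flat frame $Y$ put $P=Ye^{-Dx}$. We call $Y$ \emph{$\epsilon$-slow} if, for some $C,c>0$,
\[
|P(x)P(x')^{-1}|\le Ce^{\epsilon|x-x'|}\qquad\text{whenever }|x-x'|\le c|x|.
\]
On a sector this implies $P^{\pm1}=O(e^{2\epsilon|x|})$.

\begin{lemma}\label{Comp}
There is $\epsilon_0>0$, depending only on $D$, with the following property. Let $D'$ be diagonal with $|D-D'|\le\epsilon_0$. Let $Y$ and $Y'=Yg$ be flat frames on $B(x_0,L)$, and put $P'=Y'e^{-D'x}$. Suppose that $(P(x)P(x_0)^{-1})^{\pm1}$ and $(P'(x)P'(x_0)^{-1})^{\pm1}$ are $O(e^{\epsilon_0L})$. Then
\[
Y'(x_0)=(1+O(e^{-\epsilon_0L}))\,Y(x_0)g^0 .
\]
\end{lemma}
\begin{proof}
The matrix $X(x)=P(x_0)e^{Dx}g(x)e^{-D'x}P'(x_0)^{-1}$ is $O(e^{2\epsilon_0L})$, and $X(x_0)=1$. It is a sum $\sum X_\omega e^{\omega\cdot(x-x_0)}$ over the frequencies $\omega=w_\alpha-w'_\beta+2\pi im$.

These frequencies lie in finitely many cosets of $2\pi i\Z^\ell$, which can be separated by difference operators with constant coefficients. So Cauchy's estimate gives $|X_\omega|\le Ce^{2\epsilon_0L-|\omega|(L-C)}$. The terms that do not come from $g^0$ have $|\omega|\ge\kappa_0-\epsilon_0$, and their sum is $O(e^{-\epsilon_0L})$.
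\end{proof}

From now on $\epsilon$ is sufficiently small compared with $\epsilon_0$ and $\kappa_0$.

\subsection{Existence of slow frames}
\begin{lemma}\label{Ball}
There are $\kappa,C>0$ such that, for every $x_0$ near $[d]$, there is a flat frame $Y_{x_0}$ on $B(x_0,\kappa|x_0|)$ with $|P(x)^{\pm1}|\le Ce^{\epsilon|x-x_0|}$. In the hyperplane case this holds uniformly for $(s_1,x_0)$ near $[d]$.
\end{lemma}
\begin{proof}
Let $\eta\ll\epsilon$. After a constant change of frame, $|e^{-D\one_j}A_j-1|\le\eta$ near $[d]$. This holds on a ball about $x_0$ whose radius $L$ is proportional to $|x_0|$. Translate $x_0$ to $0$. The constants in $O(\eta)$ below depend only on $D$.

\emph{Step 1: block reduction.} We use the iteration of \cite{Ne}. Choose $\gamma$ with the $e^{w_\alpha\cdot\gamma}$ distinct. Write the matrix of the translation $\gamma$ as $A^b+O$, with $A^b$ its block part. Solve $A^bX-XA^b=-O$ pointwise, and apply the gauge transformation $1+X$. The new matrix is
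\[
A^b+(X(x)-X(x+\gamma))A^b+O(|O|^2).
\]
By Cauchy's estimate, the off-block part is halved when the radius is decreased by a large constant. After a number of steps proportional to $L$, it is $O(e^{-cL})$ on $B(0,L/2)$. The total gauge transformation is $1+O(\eta)$.

By compatibility, the off-block part $O_j$ of $A_j$ satisfies
\[
A^b(x+\one_j)O_j(x)-O_j(x)A^b(x)=(O_j(x+\gamma)-O_j(x))A^b(x)+O(e^{-cL}).
\]
The same halving argument gives $O_j=O(e^{-cL})$ on $B(0,L/4)$, with a smaller $c$. Hence, on a ball of radius $c'L$, the compatible matrices $\tilde A_j=e^{-D(x+\one_j)}A_je^{Dx}$ are $1+O(\eta)$, with off-block parts $O(e^{-cL/2})$.

\emph{Step 2: interpolation.} Solve $X(x+\one_j)=\tilde A_jX(x)$ on lattice points, with $X(0)=1$. Its iterated differences are $\Delta^\beta X=B_\beta X$, where
\[
B_{\beta+\one_j}=(\Delta_jB_\beta)\tilde A_j+B_\beta(\tilde A_j-1).
\]
Decreasing the radius by $1/\eta$ at each step, we get $|B_\beta(0)|\le O(\eta)^{|\beta|}$ for $\beta\in[0,N]^\ell$, where $N$ is a sufficiently small multiple of $L$. So the Newton polynomial
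\[
\tilde X(x)=\sum_{\beta\in[0,N]^\ell}\binom x\beta B_\beta(0)
\]
is bounded by $e^{O(\eta)|x|}$. On the polydisc of radius $N$ its off-block part is $O(C^Ne^{-cL/2})$. The Newton polynomial $\hat X$ of $X^{-1}$ satisfies the same bounds.

The functions $\tilde X\hat X-1$ and $\tilde X(x+\one_j)-\tilde A_j\tilde X$ vanish on $\{0,\dots,N-1\}^\ell$. Apply Hermite's remainder formula on the polydisc of radius $5N$. It shows that they are $O(2^{-N}e^{O(\eta)N})$ on the polydisc of radius $N$. Thus the compatible matrices $a_j=\tilde X(x+\one_j)^{-1}\tilde A_j\tilde X(x)$ are $1+O(e^{-c''L})$.

\emph{Step 3: correction.} On a square of side $K$ in $\C$, the operator $\Delta$ on bounded holomorphic functions has a right inverse of norm $O(K)$. Indeed, let $\chi(\Re x)$ be a cut-off function increasing from $0$ to $1$. Then
\[
\sum_{j\ge1}(\chi f)(x-j)-\sum_{j\ge0}((1-\chi)f)(x+j)
\]
is a smooth solution. Its $\bar\partial$ is periodic and bounded, and is removed by convolution with $\cot\pi x$.

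We can therefore solve $G(x+\one_1)=a_1G(x)$ by contraction. After this gauge transformation the other $a_j$ are periodic in $x_1$, and the construction in $x_2$ preserves this periodicity. Continuing, we obtain an exact solution $\tilde XG$ with $G-1$ exponentially small in $L$.

Undoing the gauge transformation of Step 1 on $e^{Dx}\tilde XG$ gives the required frame. We take $\kappa$ so small that conjugation by $e^{Dx}$ keeps all errors exponentially small.
\end{proof}

Combining the two lemmas gives a principle that we use repeatedly.
\begin{itemize}
\item[$(\ast)$] Suppose that a flat frame satisfies the hypothesis of Lemma \ref{Comp} on balls of radius $c|x|$, with $c\le\kappa/4$. Then it is $\epsilon$-slow, since near each $x_1$ it equals $(1+o(1))Y_{x_1}$ times a block matrix independent of $x$.
\end{itemize}
In particular $Y_{x_0}$ is $\epsilon$-slow on $B(x_0,\kappa|x_0|/4)$. Moreover, an $\epsilon$-slow frame is $\epsilon'$-slow sufficiently near $[d]$, for every $\epsilon'>0$.

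\begin{proposition}\label{Sector}
There is an $\epsilon$-slow flat frame on a sector about $d$. It satisfies $\log|P(td)^{\pm1}|=o(t)$. In the hyperplane case $s_1$ ranges over any bounded disc, and the aperture does not depend on the disc.
\end{proposition}
\begin{proof}
Let $t_N=(1+\kappa/10)^N$, with $N$ large. Multiply $Y_{t_Nd}$ on the right by a block matrix to get frames $Y_N$ such that $h_N=Y_{N+1}^{-1}Y_N$ satisfies $h_N^0=1$. By Lemma \ref{Comp}, $Y_{N+1}=(1+o(1))Y_N$ near $t_{N+1}d$.

Chaining $(\ast)$ along the ray, with $\epsilon'\to0$, gives $\log|P_N(t_Nd)^{\pm1}|=o(t_N)$. Hence $|P_N^{\pm1}|\le e^{2\epsilon\kappa t_N}$ on the ball of $Y_N$.

For a periodic matrix $h$ with block coefficients $h_{\alpha\beta,m}$, put $\omega=w_\alpha-w_\beta+2\pi im$ and
\[
\|h\|_t=\sum|h_{\alpha\beta,m}|\,e^{tH(\omega)},\qquad H(\omega)=\Re(\omega\cdot d)+\kappa|\omega|/8 .
\]
This norm is submultiplicative, and it bounds $e^{Dx}he^{-Dx}$ on $B(td,\kappa t/8)$. Cauchy's estimate on $B(t_{N+1}d,\kappa t_{N+1}/2)$ gives $\|h_N-1\|_{t_{N+1}}\le e^{-2ct_{N+1}}$, where $c=\kappa\kappa_0/10$.

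We now use Levinson's method \cite{Le}. Let $\Pi_-$ be the projection on the terms with $H(\omega)+c<0$, and let $\Pi_+=1-\Pi_-$. Consider the equations
\[
\xi_N=\sum_{j<N}\Pi_-\big((h_j-1)(1+\xi_j)\big)-\sum_{j\ge N}\Pi_+\big((h_j-1)(1+\xi_j)\big).
\]
The weights $e^{t(H(\omega)+c)}$ decrease in $t$ on the range of $\Pi_-$, and do not decrease on the range of $\Pi_+$. So the right side is a contraction for the norm $\sup_N\sup_{t_N\le t\le t_{N+1}}e^{ct}\|\xi_N\|_t$.

The solution satisfies $1+\xi_{N+1}=h_N(1+\xi_N)$. Hence the frames $Y_N(1+\xi_N)$ glue on a sector. They equal $(1+o(1))Y_N$, because $c>4\epsilon\kappa$.
\end{proof}

\subsection{Directions outside the rational hyperplanes}
Let $d$ lie on no hyperplane of $\H$, and let $Y$ be given by Proposition \ref{Sector}. For $d'$ near $d$, choose the logarithms $D'$ at $d'$ close to $D$. Let $Y'$ be an $\epsilon'$-slow frame at $d'$. Lemma \ref{Comp} gives
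\begin{equation}\label{near}
Y'=(1+o(1))\,Yg^0\quad\text{on a sector about }d',
\end{equation}
where $g^0$ is constant and commutes with $D$. If the multiplicities at $d'$ are the same as at $d$, then $g^0$ commutes with $D'$. In that case $Y$ is $\epsilon'$-slow with respect to $D'$ near $d'$, for every $\epsilon'>0$.

\begin{proof}[Proof of Theorem \ref{Exist}]
If $d\notin Z$, the last remark applies to all nearby $d'$. Put $S_\alpha(s)=w_\alpha([s])\cdot s$. Then $|(Ye^{-S})^{\pm1}|\le e^{o(|s|)}$. Slowness shows that $\Re(S_\alpha(s)-w_\alpha([d'])\cdot s)$ is $\epsilon'$-Lipschitz near $d'$ for every $\epsilon'$. So $\nabla S_\alpha=w_\alpha$, and $S_\alpha$ is an index.
\end{proof}

Now let $d$ be a general point of a component of $Z$ that is not a rational hyperplane. There $\E$ is locally free, and the multiplicities are constant along $Z$. Replace $Y$ by a basis $e$ of $\A_d\Lambda_\sigma$ as in \eqref{trunc}, and put $c_\alpha=w_\alpha([s])\cdot s$ on $Z$. Formula \eqref{near} gives (S2)(a) when $d'\in Z$, and (S2)(b) when $d'\notin Z$.

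\subsection{Rational hyperplanes}\label{Hyp}
Let $d$ be a general point of $s_1=0$, and let $\sigma$ lie on the side $\Re s_1>0$. The other side is symmetric. Put $u=q_1$, $R_1=\C[u^{\pm1}]$ and $\Lambda=\Lambda_\sigma$.

Fix $\tau$ with $\Re\tau$ large. Let $\O_\tau$ be the ring of holomorphic germs at $s_1=\tau$. It is faithfully flat over the local ring of $R_1$ at $e^{2\pi i\tau}$.

Let $Y$ be the frame of Proposition \ref{Sector} for $s_1$ near $\tau$. Take a sector $U$ in the variable $x$, of small aperture $\delta$ independent of $\tau$, and put $\theta=\epsilon\delta$. Then $P^{\pm1}=O(e^{2\theta|x|})$ on $U$. Let $U'$ be the sector of half the aperture.

\subsubsection{Transport in $s_1$}
By Lemma \ref{Lat}(1), we have $A_1^{\pm1}=O(\prod_l|x|/|s_1-\alpha_l|)$ near $[d]$. By Stirling's formula there is a small $y_0>0$ with the following property.
\begin{itemize}
\item[(T)] Transport by powers of $\psi_{\one_1}$ along a horizontal segment in $|s_1|\le2y_0|x|$, at distance at least $1$ from the $\alpha_l$, has norm $O(e^{\theta|x|})$.
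\end{itemize}

For a continuous homogeneous function $\varphi$ on $U$, define the $R_1$-module
\[
\Lambda(U,\varphi)=\{v\in\Lambda\mid \nu_{(y_0|x|,\,x)}(v)\le\varphi(x)\text{ for }x\in U\}.
\]
Say that $v\in\Lambda\otimes_{R_1}\O_\tau$ has \emph{growth $\varphi$} if $|v|\le e^{\varphi(x)+o(|x|)}$ on thinner sectors, for $s_1$ near $\tau$. By (T), the elements of $\Lambda(U,\varphi)$ have growth $\varphi+\theta|x|$. Conversely,
\begin{equation}\label{flat}
v\text{ has growth }\varphi\ \Longrightarrow\ v\in\Lambda(U,\varphi+\theta|x|)\otimes\O_\tau .
\end{equation}
To see this, write $v=\sum f_iv_i$ with $f_i\in\O_\tau$ and $v_i\in\Lambda$. Transport $v$ to $s_1\approx y_0|x|$ and expand it in a splitting basis there. The Fourier coefficients in $x$ of the coordinates of the $v_i$ lie in $R_1$. The growth bound says that certain of the corresponding coefficients of $v$ vanish. These are $R_1$-linear equations in the $f_i$, so \eqref{flat} follows from flatness.

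\subsubsection{Construction of the basis}
Put
\[
\Lambda_\alpha=\Lambda(U,\Re w_\alpha\cdot x+3\theta|x|),\qquad
\Lambda'_\alpha=\Lambda_\alpha\cap\Lambda(U',\Re w_\alpha\cdot x-10\theta|x|).
\]
These modules do not depend on $\tau$.

Let $v\in\Lambda_\alpha\otimes\O_\tau$. Let $\In(v)\in\O_\tau^{r_\alpha}$ be the constant Fourier coefficient of $Y^{-1}v$ in the block $\alpha$, which has size $r_\alpha$. All other terms have relative frequency at least $\kappa_0$. As $\epsilon\ll\kappa_0$, Cauchy's estimate shows that $v-Y\In(v)$ has growth $\Re w_\alpha\cdot x-12\theta|x|$ on $U'$.

By (T) and \eqref{flat}, the kernel of $\In$ is $\Lambda'_\alpha\otimes\O_\tau$. The map $\In$ is also surjective: approximate the columns of $Y$ by elements of $\Lambda\otimes\O_\tau$ using Lemma \ref{Fourier}, and apply \eqref{flat}. Hence all localizations of $N_\alpha=\Lambda_\alpha/\Lambda'_\alpha$ are free of rank $r_\alpha$.

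Choose $r_\alpha$ elements of each $\Lambda_\alpha$ that are independent in $N_\alpha$, and call the whole family $e$. Then
\[
\det(Y_\sigma^{-1}e)=\det(Y_\sigma^{-1}Y)\,\big(\det\In(e)+\text{small}\big).
\]
By Lemma \ref{Fourier}, the largest part at $d$ of this element of $R$ is $p(u)$ times a monomial in $q_2,\dots,q_n$. Here $p\in R_1$ generates the same ideal of $\O_\tau$ as $\det\In(e)$, for every $\tau$.

So $e$ generates $\bigoplus N_\alpha$ outside finitely many points, and each $N_\alpha$ is finitely generated and free. Choose $e$ again, now lifting bases. Then $p$ is a unit, so $e$ is a basis of $\A_d\Lambda$. Moreover $e=(1+o(1))Y\In(e)$ for $s_1$ near $\tau$.

\subsubsection{Verification of {\rm(S2)}}
Transport the bounds for $(ee^{-Dx})^{\pm1}$ to $s_1\approx y_0|x|$. As in the proof of \eqref{flat}, they bound $\nu$ of the matrix entries relating $e$ to splitting bases there. Since $\nu$ is continuous, the bounds persist for $|\Im s_1|\le\delta_1|x|$, for some $\delta_1>0$. Transporting back, we get
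\begin{equation}\label{bound}
(ee^{-Dx})^{\pm1}=O(e^{5\theta|x|}).
\end{equation}
This holds for $x$ in a sector of aperture $\delta/4$ and $|s_1|\le\delta_1|x|$, provided that $\Re s_1$ or $|\Im s_1|$ is large.

For $s_1$ near $\tau$ the frame $e$ is slow. By \eqref{near}, applied in the variable $x$, we may repeat this argument at any nearby point of $Z$, with the logarithms at that point and with $\theta$ arbitrarily small. This gives (a), with $c_\alpha=w_\alpha([x])\cdot x$.

Let $s\in\Omega\setminus Z$ be near $d$. By \eqref{bound} and $(\ast)$, the frame $e$ is slow in $x$ on a sector about $s$. Let $e'=eg$ be a slow splitting basis at $s$. Lemma \ref{Comp} gives $e'=(1+o(1))eg^0(u)$.

If $s_1$ is real, then $g^0$ is a Laurent polynomial matrix that is invertible for all $u\ne0$. Otherwise we truncate it by Lemma \ref{Fourier}. In both cases $eg^0$ is a splitting basis as in (b). This completes the proof of Theorem \ref{ThS2}. \qed

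\section{Proof of Theorem \ref{Ext}}\label{SExt}

By Theorem \ref{Codim3} it suffices to extend $\E$ near a general point $z\in Z_\infty$. For the same reason we may discard a nowhere dense analytic subset of $Z_\infty$ finitely many times.

We may assume that $\hbar=1/s_n$ is a local equation of $H_\infty$. Let $B\subset H_\infty$ be a small polydisc about $z$, with coordinates $p=(y,y')$ in which $Z_\infty$ is $y=0$. Put $B^*=B\setminus Z_\infty$. There are two cases.
\begin{itemize}
\item In the \emph{hyperplane case} we may assume that $Z$ is $s_1=0$ near $z$ and that $y=s_1/s_n$. Put $\rho=s_1$.
\item Otherwise we speak of the \emph{turning case}. Put $\rho=s_n$.
\end{itemize}
In both cases $(p,\rho)$ are coordinates over $B^*$. Put $u=e^{2\pi i\rho}$.

\subsection{The graded model}
Cover $B\times\{0<|\hbar|\ll1\}$ by finitely many sectors in $\arg\hbar$ on which (S2) applies. In the hyperplane case cut each sector into two halves, overlapping in a thin strip about $\Re\rho=a_1$. On each chart we have a frame $e^I$ of $\E$.

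Multiplying by monomials, we make the functions $c_i$ equal whenever they are congruent on $Z$ modulo $2\pi i\,\Z^n\cdot s$. Extend them off $Z$ as homogeneous holomorphic functions, independent of $s_1$ in the hyperplane case. Let $c$ be the diagonal matrix that they form.

Write $e^I=e^Jg$. By (S2)(a), we have $\nu_s(g_{ji})+\Re(c_j-c_i)\le0$ on an open subset of $Z$. Apply the open mapping argument of Lemma \ref{Generic} on $Z$, after clearing denominators in $u$. It gives
\begin{equation}\label{graded}
e^cge^{-c}=g^0+O(e^{-\kappa|s|}),
\end{equation}
where $g^0$ has entries in $k$ and commutes with $c$. The constant $\kappa>0$ remains valid when $B$ is shrunk.

The $g^0$ form a cocycle, which defines a bundle $\E^0$. They also define a local system $W$ of $k$-vector spaces on the circle of $\arg\hbar$. In the hyperplane case $W$ contains two $\C[u^{\pm1}]$-lattices $W_\pm$, coming from the two kinds of half-sectors. In the turning case we put $W_\pm=\C[u^{\pm1}]\otimes W$ and extend scalars to $\C(u)$.

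By \eqref{graded} and (S2)(a), the map $e^I\mapsto e^Jg^0$ differs from the identity by a map that strictly decreases $\nu_s$, for $s\notin Z$ close to $Z$. So it preserves $\nu_s$. Hence the functions $\nu_s-\Re c$ on the summands $W_c$ glue.

By (S2)(b) these functions are locally split, and by bases of $W_\pm$ when $\pm\rho>0$. The indexes have the form $\rho\,\varphi_i(p)$. By \S\ref{Index}, $\varphi_i$ is the sum of a rational multiple of $\log y$ and a function holomorphic in $(y^{1/N},y')$. In the turning case the logarithm is absent.

Put $\lambda_i=e^{-\varphi_i}$. Let $\chi(p,\zeta)$ be the monic polynomial whose roots are the distinct $\lambda_i$. Its coefficients are meromorphic on $B$. We may assume that its roots are simple on $B^*$.

\subsection{An approximation that is rational in $\rho$}
For fixed $p$ and large $|\rho|$, the bundle $\E^0$ is glued from $\O\otimes W_+$ on a right half-plane and $\O\otimes W_-$ on a left half-plane. Identify the two along the upper half of the common strip. On the lower half they are then glued by the monodromy $\mu$ of $W$, suitably oriented.

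The maps $\mu^{\pm1}$ raise $\nu$ by at most $C|\rho|$, uniformly on $B^*$. In the turning case this is because $\mu$ is constant and the $\varphi_i$ are bounded. In the hyperplane case $\mu^{\pm1}$ is the monodromy about $y=0$ at fixed $\rho$, and the $y\partial_y\varphi_i$ are bounded.

Take $N$ large and $b\in\C$ general, and put
\[
J=\frac{1+bu^N\mu}{1+bu^N}.
\]
This matrix is holomorphic and invertible on a thin strip. It commutes with $\mu$, so it is single-valued over $B^*$. In the frames $ee^{-\rho\varphi}$ given by splitting bases, $J-1$ is exponentially small as $\Im\rho\to+\infty$, and $J\mu^{-1}-1$ is exponentially small as $\Im\rho\to-\infty$.

Glue the two half-planes by $J$ along the whole strip. The proof of Lemma \ref{Generic} extends the resulting bundle to a bundle $\F$ on $B^*\times\P^1_\rho$. It carries two commuting operators, for which the sections of $W$ are flat.
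\begin{itemize}
\item The translation $T$ by $\rho\mapsto\rho+1$ is an isomorphism outside finitely many divisors $\rho=\text{const}$. At $\rho=\infty$ it is semisimple, with eigenvalues $\lambda_i$.
\item The flat connection $\nabla$ along $B^*$ is holomorphic for finite $\rho$. At $\rho=\infty$ it has a simple pole, with leading term $\rho\,d\log\lambda_i$ on the eigenspaces of $T$.
\end{itemize}

\subsection{Extension of the approximation}
\begin{proposition}\label{Iso}
After $B$ is shrunk, $\F$ extends to a reflexive coherent sheaf $\widetilde\F$ on $B\times\P^1$. It is preserved by $y\nabla_y$ for finite $\rho$. At a general point of $y=0$, no two eigenvalues of the residue differ by a nonzero integer.
\end{proposition}

We use the following facts on regular holonomic $\mathcal D$-modules on complex manifolds \cite{KK,Ka,Me}. They are equivalent to perverse sheaves, they have global good filtrations, and they are stable under localization and proper direct image.

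\begin{proof}
\emph{Step 1: the inverse Mellin transform.} Let $\N_k$ be the direct image of $\F(k\infty)$ on $B^*$, and let $\M=\sum_{j,k}T^j\N_k$ inside the rational sections. With $\zeta=T$ and $\zeta\partial_\zeta=-\rho$, this is a $\mathcal D$-module on $B^*\times\C^*_\zeta$, algebraic in $\zeta$. Locally on $B^*$ it is generated by $\N_k$ for large $k$.

The vector fields tangent to $\zeta\chi=0$ are generated by $\chi(T)\rho$ and the operators $\nabla_\xi-b_\xi(T)\rho$. Here $\xi$ is a vector field on $B^*$, and $b_\xi$ is the polynomial of degree less than $\deg\chi$ with $b_\xi(\lambda_i)=\xi\log\lambda_i$.

These operators do not raise the order of pole at $\rho=\infty$. So they map $\N_k$ into the direct image of $(\sum_{j=0}^{\deg\chi}T^j\F)(k\infty)$. For large $k$ this equals $\sum_{j=0}^{\deg\chi}T^j\N_k$, by Serre vanishing. Hence they preserve the coherent module $\O[T]\N_k$. The same argument applies at $\zeta=\infty$ to $\O[T^{-1}]\N_k$.

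Thus $\M$ is the localization at $\zeta=0,\infty$ of a module generated by a coherent logarithmic module. So it is regular holonomic on $B^*\times\P^1_\zeta$. Its singular divisor has analytic closure in $B\times\P^1_\zeta$. Taking the direct image of its perverse sheaf, we extend it to a regular holonomic module $\widetilde\M$, localized along $y=0$ and $\zeta=0,\infty$.

\emph{Step 2: a meromorphic structure.} Let $\mathbb F=\Mer(B)(\rho)$. Consider the global sections of coherent $\O$-submodules of $\widetilde\M$. They restrict to sections of $\F$ that are rational in $\rho$. Let $M_0$ be their $\mathbb F$-span. It is stable under $T^{\pm1}$ and $\nabla$. It spans $\F$ generically, since $\widetilde\M$ has a good filtration.

Any $r+1$ such sections satisfy, near a point of $B^*$, a linear relation that is polynomial in $\rho$. Relations of given degree form a coherent torsion-free sheaf on $B$, by Grauert's theorem. So there is a relation on $B$, and $\dim_{\mathbb F}M_0=r$.

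For $\rho_0$ outside a countable set, specialize a basis of $M_0$ at $\rho=\rho_0$. The resulting connection on $B$ embeds, at general points of $y=0$, into the direct image of $\widetilde\M\otimes\zeta^{\rho_0}$. Indeed, on $B^*$ that direct image is $\F|_{\rho=\rho_0}$. So the specialization has a regular singularity along $y=0$.

By Fuchs' criterion for a cyclic vector, $(M_0,\nabla_y)$ is regular along $y=0$. By shearing, it has there a logarithmic lattice over $\mathbb F$ whose residue is as in the statement.

\emph{Step 3: the lattices.} Take a basis of $M_0$ consisting of sections of some $\F(k\infty)$. Its connection matrix has entries in $\mathbb F$. Outside the poles of this matrix, Liouville's formula shows that the determinant of the basis can vanish only on finitely many divisors $\rho=\text{const}$.

Hence we can define a reflexive coherent sheaf $\G$ on $B\times\P^1$ as follows. Along $y=0$ take the lattice of Step 2. Along every other prime divisor $Q$ take $M_0\cap\F_Q$. It remains to show that this lattice generates $\F_Q$.

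If $Q$ is not of the form $\rho=\text{const}$, this holds because the lattice is stable under $\nabla$, which is holomorphic and transversal to $Q$.

Let $Q$ be $\rho=\rho_0\ne\infty$. The kernel of $\G|_Q\to\F|_Q$ is a flat subbundle over $B^*$. The connection $\G|_Q$ is logarithmic along $y=0$, so this subbundle is meromorphic on $B$ \cite{De}. By the definition of $\G$ it has no nonzero meromorphic section. So it vanishes.

Let $Q$ be $\rho=\infty$. Let $\mathbb K$ be an algebraic closure of the field of meromorphic germs at a point of $B^*$. By the proof of Lemma \ref{Generic}, the completion of $\F_Q$ over $\mathbb K[[1/\rho]]$ has a basis in which $T$ has matrix $\lambda(1+1/\rho)^{-L}$. Here $\lambda$ is diagonal, $L$ is a complex matrix commuting with $\lambda$, and the eigenvalues of $L$ have real parts in $[0,1)$.

Only one lattice has such a basis. Indeed, let a matrix with leading term $X\rho^j$ relate two such bases. Comparing two coefficients gives $LX-XL'=jX$, so $j=0$. The lattice is therefore invariant under $\mathrm{Aut}(\mathbb K/\Mer(B))$, and is defined over $\mathbb F$.

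Hence $\widetilde\F=\G$ is the required extension.
\end{proof}

\subsection{Extension of the graded model}
Recall the uniqueness of logarithmic extensions \cite{De}. Suppose that two logarithmic connections have the same residue eigenvalues, and that no two of these differ by a nonzero integer. Then every horizontal isomorphism between them extends across the divisor.

For large $|\rho|$, the bundles $\E^0$ and $\F$ coincide on each half-plane. By uniqueness, the extensions across $y=0$ given by $\widetilde\F$ glue to an extension of $\E^0$.

We may assume that $\widetilde\F$ is locally free at $(z,\infty)$. A frame there gives frames of $\E^0$ on the two half-planes. Their transition matrix is given by $J$ or by $J\mu^{-1}$. It is $1+O(e^{-c|\rho|})$ on a circle $|y|=\text{const}$, and hence inside the circle by the maximum principle. So Lemma \ref{Glue} extends $\E^0$ across $\rho=\infty$ near $y=0$. Where $y\ne0$, the frames of this extension are adapted to $ee^{-\rho\varphi}$.

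In the turning case the monodromy about $y=0$ is trivial. We may take all residue eigenvalues equal to zero, and the extension across $y=0$ is then the original $\E^0$. Since $\hbar=1/\rho$, we have extended $\E^0$ to a neighborhood of $z$.

In the hyperplane case, $(y,y',1/\rho)$ is one chart of the blow-up of $\P^n$ along $Z_\infty$. The other chart is $(\hbar,y',\rho)$, in which $\hbar=0$ is the exceptional divisor. On each half-plane in $\rho$, the bundle $\E^0$ is $\O\otimes W_\pm$. So it is horizontally isomorphic to $\F$ with $y$ replaced by $\hbar$.

Use $\widetilde\F$ to extend it across $\hbar=0$. The residue eigenvalues are the same in all charts, so by uniqueness these extensions glue to each other and to the previous one. Take the direct image under the blow-up, and then its double dual.

In both cases we may now assume that $\E^0$ has a holomorphic frame $h$ near $z$, adapted where $y\ne0$.

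\subsection{End of the proof}
Let $\Phi_I$ be the matrix of $h$ on the chart $I$, so that $\Phi_J=g^0\Phi_I$. Since $h$ is adapted, (S2)(a) gives
\begin{equation}\label{Phi}
\Phi_I^{\pm1}=O(e^{\theta(\delta)|s|})\quad\text{on }|y|=\delta,\qquad\text{where }\theta(\delta)\to0\text{ as }\delta\to0.
\end{equation}

Such a bound also holds for $|y|\le\delta$. In the turning case this is the maximum principle.

In the hyperplane case, there is a polynomial $p_0(u)$ such that $p_0\Phi_I^{\pm1}$ continue holomorphically through the opposite half-sector to the whole disc $|y|\le\delta$. Polynomials in $u^{\pm1}$ are $O(e^{C\delta|s|})$ there. So is $1/p_0$, outside small discs in $\rho$ about its poles. Apply the maximum principle on $|y|\le\delta$, and then on these small discs. We obtain \eqref{Phi} with $\theta(\delta)+C\delta$ in place of $\theta(\delta)$.

Choose $\delta$ so that this exponent is less than $\kappa/3$. By \eqref{graded}, the frames $e^Ie^{-c}\Phi_I$ of $\E$ agree up to small errors. Lemma \ref{Glue} gives a holomorphic frame of $\E$ near $z$. It is adapted where $y\neq0$, because $h$ is. So it defines an extension of $\E$ across $z$ that agrees with the one of Lemma \ref{Generic}. This proves Theorem \ref{Ext}. \qed

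\end{document}
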